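\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spec}{spec}

\title[Periodic perturbations of hyperbolic spaces]{Periodic perturbations of hyperbolic spaces, spectral gaps and absolute continuity at all energies}
\author{Claude}
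\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spectral type of a rank one symmetric space of noncompact type is stable under periodic perturbations. For every metric close to a negatively curved locally symmetric metric on a closed manifold, and every small smooth potential, the spectrum on the universal cover is a single half-line and is purely absolutely continuous. This follows from a holomorphic continuation of the resolvent to a strip around the whole spectrum, threshold included. As a consequence we obtain exponential local decay for the shifted wave equation.
\end{abstract}

\maketitle

\section{Introduction}

Periodic Schr\"odinger operators on Euclidean space are studied by means of the Floquet transform. It leads to Thomas' theorem on absolute continuity \cite{Th}, and to the finiteness of the number of spectral gaps for smooth potentials in dimension at least two \cite{Pa}; see the survey \cite{Ku}. No comparable tool is available when the group of periods is the fundamental group of a negatively curved manifold.

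Let $(M,g_0)$ be a closed locally symmetric manifold of negative curvature and dimension $n\ge2$. Thus $M=\Gamma\backslash X$, where $X$ is a real, complex or quaternionic hyperbolic space, or the Cayley plane. We normalize the maximum of the sectional curvature to be $-1$. We deal with the self-adjoint operators
\begin{equation}\label{H}
H=-\Delta_g+V\qquad\text{on }L^2(X,g),
\end{equation}
where the metric $g$ and the real potential $V$ are smooth and $\Gamma$-invariant. For $(g,V)=(g_0,0)$ the spectrum is $[\rho^2,\infty)$, where $2\rho$ is the volume entropy, and it is purely absolutely continuous. The problem is whether this picture survives a small perturbation. The perturbation does not decay at infinity, so it could a priori open gaps or create singular spectrum at any energy. On the real line, for instance, every nonconstant periodic potential opens a gap.

Let us recall what is known. Sunada \cite{Su} and Br\"uning and Sunada \cite{BS} proved that the spectrum is a locally finite union of intervals when $\Gamma$ has the Kadison property. These intervals may be points, and eigenvalues do occur on some nonabelian coverings \cite{KOS}. Karp and Peyerimhoff \cite{KP} estimated the length of the gaps on real hyperbolic space, and Marcolli and Mathai \cite{MM} conjectured that their number is finite. Criteria for absolute continuity in terms of convex functions go back to Xavier \cite{Xa}. The closest earlier result is due to Ballmann, Mukherjee and Polymerakis \cite{BMP}. They prove absolute continuity, and determine the spectrum, for homogeneous and for asymptotically harmonic Hadamard manifolds. Among universal covers of closed negatively curved manifolds these classes contain only symmetric spaces (see \cite{BCG}). In variable curvature, Ledrappier and Lim \cite{LL} described the Green function as the energy increases to the bottom of the spectrum.

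Our main result solves the stability problem in every dimension.

\begin{theorem}\label{main}
There exist $m\in\mathbb N$ and $\eps,\eta>0$, depending only on $(M,g_0)$, with the following property. Suppose
\begin{equation}\label{small}
\|g-g_0\|_{C^m(M)}+\|V\|_{C^m(M)}\le\eps,
\end{equation}
and set $E_0=\inf\spec H$. Then:
\begin{enumerate}[(i)]
\item $\spec H=[E_0,\infty)$, and the spectrum is purely absolutely continuous;
\item for every ball $B\subset X$, the operator $\mathbf 1_B(H-E_0-\kappa^2)^{-1}\mathbf 1_B$ extends holomorphically from $\Im\kappa>0$ to $\Im\kappa>-\eta$, and its norm on $L^2$ is $O((1+|\kappa|)^n)$ for $|\Im\kappa|<\eta$.
\end{enumerate}
\end{theorem}

The theorem is perturbative. We do not settle the question of absolute continuity for an arbitrary negatively curved metric or for large potentials.

Let us give an overview of the proof. We construct the Green function, away from the diagonal, as an exponential $e^{W(x,y)}$. This leads to a Riccati equation for $\nabla_xW$, which we solve by contraction in an algebra of periodic functions. The model for this is the recursion for Green functions on trees, whose stability underlies Klein's theorem \cite{Kl}. The linearized equation involves a divergent integral of Poincar\'e type, which describes waves that travel out and are reflected back. Its holomorphic continuation is the core of the paper (Section \ref{cont}).

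At bounded energies the continuation follows from mixing of the geodesic flow of $g_0$. A pole at the threshold is avoided by treating the energy as one of the unknowns. At large energies we need an estimate that is uniform in $g$. We follow the general scheme of Dolgopyat \cite{Do} for transfer operators, but we obtain the cancellation from the self-adjointness of $H$, applied at twice the frequency. Theorem \ref{main} is proved in Section \ref{conseq}.

\subsection*{Notation}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$. The constant is independent of all points of $X$, of the spectral parameter, and of $(g,V)$ satisfying \eqref{small}. We use finitely many estimates, each involving finitely many derivatives of $g$ and $V$, and this determines $m$. We fix $\beta=1/4$. The number $\eta$ is smaller than a suitable absolute constant and than $c_0/8$, with $c_0$ from Lemma \ref{equi}. In exponents, $O(\eta)$ has an absolute implied constant. Products of complex gradients are bilinear. Functions on $X\times X$ are always invariant under the diagonal action of $\Gamma$, and differential operators act on their first variable unless otherwise indicated.

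\section{Preliminaries}

We work with a \emph{background}, which is either $(g_0,0)$ or $(g,V)$. The distance $d$, the derivatives $\nabla$, $\Delta$ and the volume refer to the background metric, and $H^\flat$ is the operator \eqref{H} of the background. For small $\eps$ the curvature lies in $[-5,-(9/10)^2]$. We denote by $\Theta(x,y)$ the volume density at $x$ in polar coordinates around $y$. For $g_0$ it equals $(\sinh d)^{n-1}(\cosh d)^\nu$ with $\nu\in\{0,1,3,7\}$. Hence $2\rho=n-1+\nu$ and $1/2\le\rho\le n-1$.

\subsection{Function spaces}
We use the Gromov product
$$(x|y)_p=\tfrac12\big(d(x,p)+d(p,y)-d(x,y)\big).$$
The following facts are standard \cite[Chapter III.H]{BH}. We have $(x|y)_p=d(p,[x,y])+O(1)$ and
\begin{equation}\label{hyp}
(x|z)_p\ge\min\big((x|y)_p,(y|z)_p\big)-O(1).
\end{equation}
If $p\in[x,o]$ and $(y|o)_x=d(x,p)+O(1)$, then
\begin{equation}\label{tripod}
(x|y)_p=O(1),\qquad (o|y)_p=O(1).
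\end{equation}
Along $[y,y']$, parametrized by arc length $t$, the distance to $p$ is at least $(y|y')_p+|t-t_0|$ for some $t_0$. Consequently, if $\alpha>0$ and $|h(y)-h(y')|\le e^{-\alpha d(p,y)}$ whenever $d(y,y')\le1$, then
\begin{equation}\label{chain}
|h(y)-h(y')|\lesssim e^{-\alpha(y|y')_p}\qquad\text{for all }y,y'\in X.
\end{equation}

\begin{definition}
For $p\in X$, the space $\cH_p$ consists of the Borel functions $h$ on $X$ for which $\|h\|_p=\sup|h|+|h|_p$ is finite, where
$$|h|_p=\sup_{d(y,y')\le1}e^{\beta d(p,y)}|h(y)-h(y')|.$$
The Banach algebra $\cB$ consists of the continuous functions $F$ on $X\times X$ for which
\begin{multline*}
\|F\|=\sup_{x,o}\|F(\cdot,o)\|_{C^{1/2}(B(x,1))}\\
+\sup_{x,\ d(o,o')\le1}e^{\beta d(x,o)}\|F(\cdot,o)-F(\cdot,o')\|_{C^{1/2}(B(x,1))}
\end{multline*}
is finite. The same norm is used for tensors in the first variable.
\end{definition}

By \eqref{chain},
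\begin{equation}\label{Fdiff}
|F(y,o)-F(y,o')|\lesssim\|F\|\,e^{-\beta(o|o')_y}.
\end{equation}
In these spaces a locally bounded family that is pointwise holomorphic in a parameter is holomorphic in norm, by Cauchy's formula.

For smooth functions on $X\times X$, or on $\{d\ge1\}$, we also set
\begin{align*}
\{f\}_J&=\sup\sum_{j=0}^J\Big(|\nabla_x^jf|+e^{d(x,y)/2}|\nabla_x^j\nabla_yf|\Big),\\
[\Phi]_J&=\sup_{d\le1}|\Phi|+\sup|\nabla_y\Phi|+\{\nabla_x\Phi\}_{J-1}.
\end{align*}
Note that $\|f\|\lesssim\{f\}_1$, and that $[\Phi]_1$ is unchanged, up to a constant, if the two variables are interchanged. By \eqref{chain},
\begin{equation}\label{grad}
\big|\nabla_y\big(\Phi(x,y)-\Phi(x',y)\big)\big|\lesssim[\Phi]_1\,e^{-(x|x')_y/2},
\end{equation}
and likewise with the variables interchanged. Taking $x'=p$ and integrating along $[p,y]$, we get
\begin{equation}\label{add}
\Phi(x,y)=\Phi(x,p)+\Phi(p,y)+O([\Phi]_1)\qquad\text{if }(x|y)_p=O(1).
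\end{equation}

\subsection{Transport equations}
We write $r=d(\cdot,y)$ and $\partial_r=\nabla r\cdot\nabla$.

\begin{lemma}\label{transport}
On $\{d\ge1\}$ we have $[d]_J\lesssim1$ for every $J$. If $\partial_r\varphi=f$ there, and $\varphi=\varphi_0$ on $\{d=1\}$, then
$$[\varphi]_J\lesssim\{f\}_{J+1}+\|\varphi_0\|_{C^{J+1}}.$$
\end{lemma}

\begin{proof}
By comparison, $U=\nabla^2r$ is bounded and $U\ge9/10$ on $\partial_r^\perp$. Apply $\nabla^j$ to $\partial_r\varphi=f$ and commute derivatives. For $A=\nabla^j\varphi$ we find
\begin{equation}\label{tensor}
\nabla_{\partial_r}A+\sum_{i=1}^jA(\dots,U\,\cdot,\dots)=\nabla^jf+\cdots,
\end{equation}
where $U$ acts in the $i$th slot. The omitted terms are linear in $\nabla^l\varphi$, $1\le l<j$. Their coefficients are built from derivatives of the curvature and from $\nabla^ir$, $1\le i\le j+1$.

The sum in \eqref{tensor} defines a symmetric operator on tensors. It annihilates the radially parallel tensor $dr^{\otimes j}$ and is at least $9/10$ on its orthogonal complement. The component of $A$ along $dr^{\otimes j}$ is $\partial_r^{j-1}f$. Gronwall's inequality and induction on $j$ give the following, for $\alpha\in\{0,1/2\}$ and bounded initial data:
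\begin{equation}\label{gron}
|\nabla^jf|\lesssim e^{-\alpha r}\ (0\le j\le J)\ \Longrightarrow\ |\nabla^j\varphi|\lesssim e^{-\alpha r}\ (1\le j\le J),
\end{equation}
provided the derivatives of $r$ are bounded. They are, by the same argument: for $j\ge3$, applying $\nabla^j$ to $|\nabla r|^2=1$ gives \eqref{tensor} for $A=\nabla^jr$, with only derivatives of $r$ of order less than $j$ on the right.

Let $D$ be differentiation in $y$ along a unit vector. Then
$$\partial_r(Dd)=0,\qquad \partial_r(D\varphi)=Df-\nabla Dd\cdot\nabla\varphi.$$
Apply \eqref{gron} to $\varphi$ with $\alpha=0$, and then to $Dd$ and $D\varphi$ with $\alpha=1/2$. Finally $D\varphi$ is bounded, since its radial derivative is integrable.
\end{proof}

In particular $\Delta d(x,y)$ changes by $O(e^{-t/2})$ if $y$ is replaced by the point of $[x,y]$ at distance $t$ from $x$. At a fixed large distance $t$ it is close to $2\rho$, by continuous dependence on the metric. Since $\partial_r\log\Theta=\Delta d$, we may choose $\eps$ so small that
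\begin{equation}\label{vol}
|\log\Theta-2\rho d|\le\eta d+O(1)\quad(d\ge1),\qquad \vol B(p,t)\lesssim e^{(2\rho+\eta)t}.
\end{equation}

\subsection{Equidistribution of spheres}
In this subsection the background is $g_0$. Let $c_v$ be the geodesic with initial vector $v$, and let $\phi_t$ be the geodesic flow. We quote the following case of \cite{Li}.

\begin{theorem}\label{mixing}
For every $0<\alpha<1$ there is $c>0$ such that, for the Liouville probability measure on $SM$ and $t\ge0$,
$$\Big|\int f_1\,(f_2\circ\phi_t)-\int f_1\int f_2\Big|\lesssim e^{-ct}\|f_1\|_{C^\alpha}\|f_2\|_{C^\alpha}.$$
\end{theorem}

For $F\in\cB$ put $F_\infty(v)=\lim_{t\to\infty}F(c_v(0),c_v(-t))$. Let $\la F\ra$ be the mean of $F_\infty$ over $SM$. The next lemma is proved by Margulis' thickening argument.

\begin{lemma}\label{equi}
There is $c_0>0$ such that, for $h\in\cH_p$ and $F\in\cB$ with $\la F\ra=0$,
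$$\Big|\int_{S_pX}h(c_v(t))\,F(c_v(t),p)\,dv\Big|\lesssim e^{-c_0t}\|h\|_p\|F\|.$$
\end{lemma}

\begin{proof}
Normalize both norms to $1$. For $v$ based in $B(p,1)$ put $h_\infty(v)=\lim_{t\to\infty}h(c_v(t))$. Geodesics with initial vectors at distance $\delta$ stay within distance $1$ for a time $\gtrsim\log(1/\delta)$. Hence $h_\infty$ and $F_\infty$ are bounded in some $C^\alpha$. Up to $O(e^{-\beta t})$, the integral equals $\int_{S_pX}h_\infty\,(F_\infty\circ\phi_t)\,dv$.

Let $d(p,p')\le\delta$, and send $v\in S_pX$ to the vector $v'\in S_{p'}X$ with the same forward endpoint. This map preserves $h_\infty$. Its Jacobian is the Poisson kernel, which is $1+O(\delta)$, and $\phi_tv$, $\phi_tv'$ are $O(\delta)$ apart for all $t\ge0$. So replacing $p$ by $p'$ changes the last integral by $O(\delta^\alpha)$. Average over $p'$ against a bump function and apply Theorem \ref{mixing}. The result is $O(\delta^\alpha+\delta^{-n-1}e^{-ct})$, and we take $\delta=e^{-ct/(2n+2)}$.
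\end{proof}

\subsection{Approximate Green functions}
We distinguish two regimes for the spectral parameter $k\in\Omega$.

\begin{enumerate}
\item[(B)] \emph{Bounded energies.} The background is $(g_0,0)$, and
$$\Omega=\{|\Re k|<\Lambda,\ |\Im k|<4\eta\}.$$
We set $\lambda=1$ and $\cB'=\{F\in\cB:\la F\ra=0\}$. Constants may depend on $\Lambda$.
\item[(L)] \emph{Large energies.} The background is $(g,V)$, and
$$\Omega=\{\lambda<\Re k<2\lambda,\ |\Im k|<4\eta\},$$
with $\lambda$ large. We set $\cB'=\cB$. Constants may depend on an integer $N>n$, to be fixed in Section \ref{conseq}, but not on $\lambda$.
\end{enumerate}

Given $R\ge1$, let $\chi(x,y)$ be a smooth function of $d(x,y)$ that vanishes for $d\le R$ and equals $1$ for $d\ge2R$.

\begin{proposition}\label{param}
In both regimes there are $R\ge1$, a scalar $c_k$, a kernel $G_k$ and a smooth function $\Phi_k$ on $X\times X$, all holomorphic in $k$, with the following properties.
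\begin{enumerate}[(i)]
\item $G_k=c_ke^{\Phi_k}$ for $d\ge R$, with $|c_k|\lesssim\lambda^n$. For $d\le2R$ we have $|G_k|+|\nabla_xG_k|\lesssim\lambda^nd^{1-n}$.
\item $[\Phi_k]_3\lesssim\lambda$, $[\Re\Phi_k]_1\lesssim1$, and
$$|\Re\Phi_k+(\rho+\Im k)d|\le\eta d+O(1).$$
\item Define $\cE$, $\sigma_0$ and $\sigma=\chi\sigma_0$ by
$$(H^\flat-\rho^2-k^2)G_k=\delta_y+\cE,\qquad (H^\flat-\rho^2-k^2)e^{\Phi_k}=\sigma_0e^{\Phi_k}.$$
In regime {\rm(B)}, $\cE=\sigma=0$. In regime {\rm(L)}, $\{\sigma\}_1\lesssim\lambda^{-N}$, and $|\cE|+|\nabla_x\cE|\lesssim\lambda^{-N}$ for $d\le2R$.
\end{enumerate}
In regime {\rm(L)}, moreover, $c_k$ is a nonzero constant times $k^{(n-3)/2}$, and $[\Phi_k-ik\tilde d]_1\lesssim1$ for a fixed smooth function $\tilde d$ of $d$.
\end{proposition}

\begin{proof}
In regime (B) we take the Green function of the symmetric space. It is radial, extends holomorphically to $\Im k>-1/2$, and has the Harish-Chandra expansion
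$$G_k=c_ke^{(ik-\rho)d}\Big(1+\sum_{j\ge1}\gamma_j(k)e^{-2jd}\Big),$$
locally uniformly in $k$; see \cite{MW}. Choose $R$ so that the sum is at most $1/2$ in modulus for $d\ge R/2$. Let $\Phi_k$ be $(ik-\rho)d$ plus the logarithm of the bracket, cut off in $\{d<R\}$. The estimates follow from Lemma \ref{transport}.

In regime (L) we take $R=1$. We start from Hadamard's parametrix \cite[Section 17.4]{Ho}. For every $l$ there are smooth $\alpha_j(x,y)$, independent of $k$, with $\alpha_0=(d^{n-1}/\Theta)^{1/2}$, such that
$$G^0=\sum_{j=0}^l\alpha_jF_j(d)\quad\text{satisfies}\quad (H-\rho^2-k^2)G^0=\delta_y+F_l(d)\,(H-\rho^2)\alpha_l.$$
Here $F_j(r)$ is a constant multiple of $(k/r)^{n/2-1-j}H^{(1)}_{n/2-1-j}(kr)$. For large $l$ the remainder is $O(\lambda^{-N})$ in $C^1(d\le4)$. By the asymptotics of the Hankel functions,
$$G^0=c_ke^{ikd+\psi^0},\qquad \psi^0=-\tfrac12\log\Theta+O(\lambda^{-1})\quad\text{in }C^\infty(1/2\le d\le4).$$

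Put $Q(\psi)=\Delta\psi+\nabla\psi\cdot\nabla\psi+\rho^2-V$. Then
\begin{equation}\label{wkb}
e^{-ikd-\psi}(H-\rho^2-k^2)e^{ikd+\psi}=-2ik\,\partial_r\psi-ik\Delta d-Q(\psi).
\end{equation}
For $\psi=\psi^0$ and large $l$, this is $O(\lambda^{-N})$ in $C^\infty(1/2\le d\le4)$. On $\{d\ge1\}$ define $\psi_0=-\frac12\log\Theta$ and
$$\partial_r\psi_{j+1}=-\tfrac12\Delta d-\frac{Q(\psi_j)}{2ik},\qquad \psi_{j+1}=\psi^0\ \text{ on }\{d=1\}.$$
By Lemma \ref{transport} and induction, $[\psi_0]_J\lesssim1$ and $[\psi_{j+1}-\psi_j]_J\lesssim\lambda^{-j-1}$ for every $J$. For $\psi=\psi_N$ the expression \eqref{wkb} equals $Q(\psi_{N-1})-Q(\psi_N)$, whose seminorms $\{\cdot\}_J$ are $O(\lambda^{-N})$. The same induction gives $\psi_N-\psi^0=O(\lambda^{-N-1})$ in $C^\infty(1\le d\le4)$.

Let $\psi$ pass from $\psi^0$ to $\psi_N$ by a cutoff in $\{2\le d\le3\}$. Set $G_k=G^0$ for $d\le2$ and $G_k=c_ke^{ikd+\psi}$ for $d\ge1$. Let $\Phi_k$ be $ikd+\psi$, cut off in $\{1/2\le d\le1\}$. Since $\psi=-\frac12\log\Theta+O(d/\lambda)$, the last estimate in (ii) follows from \eqref{vol} for large $\lambda$.
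\end{proof}

\begin{lemma}\label{L2}
In regime {\rm(L)}, if $\Im k=3\eta$, the operator with kernel $G_k$ has norm $O(\lambda^{-1})$ on $L^2(X)$.
\end{lemma}

\begin{proof}
We first apply Schur's test to the kernel $e^{-(\rho+2\eta)d}$, with the test function $u=e^{-(\rho+\eta)d(o,\cdot)}$. Given $x$, sort the points $y$ by the integer parts of $s=(y|o)_x$ and $l=(x|o)_y$. By \eqref{tripod} and \eqref{vol},
$$\int e^{-(\rho+2\eta)d(x,y)}\frac{u(y)}{u(x)}\,dy\lesssim\sum_{s,l\ge0}e^{(2\rho+\eta)l-(\rho+2\eta)(s+l)+(\rho+\eta)(s-l)}\lesssim1.$$
Therefore $G_k$ is bounded on $L^2$, and $\cE$ has norm $O(\lambda^{n-N})$. It follows that $G_k=(H-\rho^2-k^2)^{-1}(I+\cE)$. Since $H$ is self-adjoint and $\Im k^2\gtrsim\lambda$, the claim follows.
\end{proof}

\section{Continuation results for Poincar\'e type integrals}\label{cont}

We often omit the index $k$. Set $w(x,y)=e^{\Phi(x,y)+\Phi(y,x)}$ and
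$$I_p(h,F)=\int_Xh(y)\,w(p,y)\,F(y,p)\,dy,\qquad h\in\cH_p,\quad F\in\cB'.$$
By Proposition \ref{param} (ii) and \eqref{vol}, this converges absolutely if $\Im k>2\eta$. On all of $\Omega$ we have
\begin{equation}\label{abs}
\int_X|w(p,y)|\,e^{-\beta d(p,y)}\,dy\lesssim1.
\end{equation}

\begin{theorem}\label{poincare}
In both regimes the bilinear form $I_p$ extends holomorphically to $\Omega$, and
$$|I_p(h,F)|\lesssim\lambda^4\|h\|_p\|F\|.$$
\end{theorem}

In regime (B) this follows from Lemma \ref{equi} in polar coordinates. Indeed, $w\Theta$ is radial and $O(e^{8\eta d})$, and $8\eta<c_0$.

\subsection{Large energies}
We now prove Theorem \ref{poincare} in regime (L). Fix $p$ and put $T=12\log\lambda$, so that $e^{-\beta T}=\lambda^{-3}$.

Choose a Lipschitz function $\vartheta\ge0$, supported within a bounded distance of $p$, with $\sum_{\gamma\in\Gamma}\vartheta(\gamma^{-1}\cdot)=1$. If $d(p,y)\ge T$, let $y_T$ be the point of $[p,y]$ at distance $T$ from $p$, and put $\theta_\gamma(y)=\vartheta(\gamma^{-1}y_T)$. Otherwise put $\theta_\gamma(y)=0$. Only those $\gamma$ with $d(p,\gamma p)=T+O(1)$ contribute, and all sums below are restricted to them. We write $q=\gamma^{-1}p$.

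If $\theta_\gamma(\gamma y)\ne0$, then $[q,y]$ passes near $p$. Hence, within distance $1$ of such a point $y$,
\begin{equation}\label{supp}
(q|y)_p=O(1),\qquad d(p,\gamma y)=T+d(p,y)+O(1).
\end{equation}
By comparison, moving $y$ a distance at most $1$ moves $y_T$ by $O(e^{-\beta(d(p,y)-T)})$. Thus $\|\theta_\gamma(\gamma\,\cdot)\|_p\lesssim1$. Define
$$\cL h(y)=\sum_\gamma a_\gamma(y)h(\gamma y),\qquad a_\gamma(y)=\theta_\gamma(\gamma y)\frac{w(q,y)}{w(p,y)},$$
and give $\cH_p$ the norm $\|h\|_*=\sup|h|+\lambda^{-2}|h|_p$.

\begin{proposition}\label{contraction}
For $k\in\Omega$ we have $\|\cL\|_*\lesssim\lambda^{O(\eta)}$ and $\|\cL^2\|_*\lesssim\lambda^{-1/16+O(\eta)}$.
\end{proposition}

\begin{proof}
Let $\|h\|_*\le1$. By \eqref{supp}, \eqref{grad}, and \eqref{add} applied to $\Re\Phi$,
$$\sup|a_\gamma|+\lambda^{-1}|a_\gamma|_p\lesssim|w(q,p)|\lesssim e^{-2\rho T}\lambda^{O(\eta)}.$$
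There are $O(e^{2\rho T}\lambda^{O(\eta)})$ terms. In the region \eqref{supp}, composition with $\gamma$ gains a factor $e^{-\beta T}$ in the seminorm of $h$. Therefore
\begin{equation}\label{LY}
\sup|\cL h|\lesssim\lambda^{O(\eta)},\qquad
|\cL h|_p\lesssim\lambda^{O(\eta)}\big(\lambda\sup|h|+\lambda^{-3}|h|_p\big)\lesssim\lambda^{1+O(\eta)}.
\end{equation}
This proves the first claim, and gives $\lambda^{-2}|\cL^2h|_p\lesssim\lambda^{-1+O(\eta)}$. It remains to bound $\sup|\cL^2h|$.

\emph{Reduction to an average.}
Fix $\delta\le1$ below the injectivity radius of $M$. Let $Z=\{x:|d(p,x)-T|\le O(1)\}$ be a shell that contains all the balls $B(\gamma p,\delta)$ in question. If $a_\gamma(y)\ne0$ and $x'\in B(\gamma p,\delta)$, then $(\gamma y|x')_p=T+O(1)$. By \eqref{chain} and \eqref{LY}, $\cL h(\gamma y)$ differs from $\cL h(x')$ by $O(\lambda^{-2+O(\eta)})$. Averaging over $x'$, we obtain
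\begin{equation}\label{average}
\sup|\cL^2h|\lesssim\lambda^{O(\eta)}\Big(e^{-2\rho T}\int_Z|\cL h(x')|\,dx'+\lambda^{-2}\Big).
\end{equation}
For the same reason,
\begin{equation}\label{freeze}
\cL h(x')=\sum_\gamma a_\gamma(x')h(\gamma p)+O(\lambda^{-1+O(\eta)}).
\end{equation}

\emph{Comparison with the Green function at the double frequency.}
Put $k'=2\Re k+3i\eta$ and $\Phi'=\Phi_{k'}$, and define
$$\Xi(x,y)=\Phi(x,y)+\Phi(y,x)-\Phi'(x,y).$$
The large terms cancel, so $[\Xi]_1\lesssim1$. By \eqref{grad} and \eqref{add}, the functions
$$b_\gamma(y)=\theta_\gamma(\gamma y)\,e^{\Xi(q,y)-\Xi(p,y)-\Xi(q,p)}$$
satisfy $\|b_\gamma\|_p\lesssim1$. Let $x\in B(q,\delta)$ and $x'\in Z$, with $(q|x')_p=O(1)$. Then \eqref{grad}, in the first variable, gives
$$\Phi'(q,x')-\Phi'(q,p)=\Phi'(x,x')-\Phi'(x,p)+O(\lambda e^{-T/2}).$$
Consequently
\begin{equation}\label{factor}
a_\gamma(x')=b_\gamma(x')\,w(q,p)\,e^{\Phi'(x,x')-\Phi'(x,p)-\Phi'(p,x')}\big(1+O(\lambda^{-5})\big),
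\end{equation}
and the exponential here is bounded, by \eqref{add}.

Next we freeze $b_\gamma$. Let $t=\frac14\log\lambda$. Using a $1$-net in the sphere of radius $t$ about $p$, split $Z$ into Borel sets $Z_1,\dots,Z_J$ such that $(y|y')_p\ge t-O(1)$ within each set. By \eqref{vol} we can take $J\lesssim\lambda^{\rho/2+O(\eta)}$. Pick $y_j\in Z_j$. By \eqref{chain},
$$b_\gamma(x')=b_\gamma(y_j)+O(\lambda^{-1/16}),\qquad x'\in Z_j.$$
If either of these two values of $b_\gamma$ is nonzero, then $(q|x')_p=O(1)$, by \eqref{supp} and \eqref{hyp}. We insert this into \eqref{factor}, average over $x\in B(q,\delta)$, and use \eqref{freeze}. For $x'\in Z_j$ the result is
\begin{equation}\label{wave}
\cL h(x')=e^{-\Phi'(p,x')}\,c_{k'}^{-1}\int f_j(x)\,G_{k'}(x,x')\,dx+O(\lambda^{-1/16+O(\eta)}).
\end{equation}
Here $f_j$ is supported in the disjoint balls $B(q,\delta)$, on which
$$f_j(x)=\frac{h(\gamma p)\,b_\gamma(y_j)\,w(q,p)\,e^{-\Phi'(x,p)}}{\vol B(q,\delta)}.$$

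We have $|f_j|\lesssim e^{-\rho T}\lambda^{O(\eta)}$, so $\|f_j\|_{L^2}\lesssim\lambda^{O(\eta)}$. By Lemma \ref{L2}, the operator $c_{k'}^{-1}G_{k'}$ and its transpose have norm $O(\lambda^{-(n-1)/2})$. By the Cauchy--Schwarz inequality, the main terms in \eqref{wave} contribute to $\int_Z|\cL h|$ at most a constant times
$$e^{\rho T}\lambda^{-(n-1)/2+O(\eta)}(J\vol Z)^{1/2}\lesssim e^{2\rho T}\lambda^{\rho/4-(n-1)/2+O(\eta)}.$$
Since $\rho\le n-1$, the last exponent is at most $-1/4+O(\eta)$. Now \eqref{average} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poincare} in regime {\rm(L)}]
Let $\Im k>2\eta$. Changing variables by $\gamma$ in each term of $I_p(\cL h,F)$, we find
\begin{multline*}
I_p(h-\cL h,F)=\int_{d(p,y)<T}h(y)w(p,y)F(y,p)\,dy\\
+\sum_\gamma\int\theta_\gamma(y)h(y)w(p,y)\big(F(y,p)-F(y,\gamma p)\big)\,dy.
\end{multline*}
On the support of $\theta_\gamma$, the last bracket is $O(\|F\|e^{-\beta(d(p,y)-T)})$ by \eqref{Fdiff}. By \eqref{abs}, the right-hand side is holomorphic in $\Omega$ and is $O(\lambda^3\|F\|\sup|h|)$. For small $\eta$ and large $\lambda$, Proposition \ref{contraction} shows that
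$$(I-\cL)^{-1}=(I+\cL)(I-\cL^2)^{-1}$$
is holomorphic in $\Omega$, with norm $O(\lambda)$. Replacing $h$ by $(I-\cL)^{-1}h$ proves the theorem.
\end{proof}

\subsection{The linearized Riccati equation}
We return to both regimes. For $\Im k>2\eta$ and $F\in\cB'$, define
\begin{align*}
SF(x,o)&=\int G(x,y)\,e^{\Phi(y,o)-\Phi(x,o)}F(y,o)\,dy,\\
\cR F(x,o)&=\int\big(\cE(x,y)-\sigma(x,o)G(x,y)\big)e^{\Phi(y,o)-\Phi(x,o)}F(y,o)\,dy.
\end{align*}
By Proposition \ref{param} (iii), in the sense of distributions,
\begin{equation}\label{linear}
\big(-\Delta-2\nabla\Phi\cdot\nabla+\sigma_0-\sigma\big)SF=F+\cR F.
\end{equation}
Recall that $\sigma_0=\sigma$ for $d\ge2R$, and that $\cR=0$ in regime (B).

\begin{proposition}\label{linprop}
The operators $S$ and $\cR$ extend holomorphically to $\Omega$, and \eqref{linear} remains valid. There is $C_0$, depending only on $n$, such that
\begin{gather*}
\sup_o|SF(o,o)|+\|\nabla SF\|+\|\nabla^2SF\|\lesssim\lambda^{C_0}\|F\|,\\
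\|\cR F\|\lesssim\lambda^{C_0-N}\|F\|.
\end{gather*}
\end{proposition}

\begin{proof}
Let $\|F\|\le1$. Call an amplitude $a(x,y,o)$ \emph{admissible} if
\begin{gather*}
|a|\lesssim e^{-(y|o)_x/2},\qquad |\nabla_ya|\lesssim e^{-d(x,y)/2},\qquad |\nabla_oa|\lesssim e^{-d(x,o)/2},\\
|\nabla_y\nabla_oa|\lesssim e^{-(d(x,y)+d(x,o))/2}.
\end{gather*}
For such an amplitude, holomorphic in $k$, consider
$$A(x,o)=\int a(x,y,o)\,e^{\Phi(x,y)+\Phi(y,o)-\Phi(x,o)}F(y,o)\,dy.$$
We claim that $A$ extends holomorphically to $\Omega$, and that for $d(o,o')\le1$
\begin{equation}\label{claim}
|A(x,o)|+e^{\beta d(x,o)}|A(x,o)-A(x,o')|\lesssim\lambda^6.
\end{equation}

Fix $x,o$ and put $D=d(x,o)$. The functions
$$\omega_s(y)=\max\big(0,1-|(y|o)_x-s|\big),\qquad s=0,\dots,\lceil D\rceil,$$
sum to $1$. Let $p=p_s\in[x,o]$ be at distance $\min(s,D)$ from $x$, and write $l=d(p,y)$. Within distance $1$ of the support of $\omega_s$, \eqref{tripod} gives
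$$d(x,y)=s+l+O(1),\qquad d(o,y)=D-s+l+O(1).$$
Applying \eqref{grad} to the distance function, we get $\|\omega_s\|_p\lesssim1$. For $d(o,o')\le1$ set
\begin{gather*}
\Psi=\Phi(x,y)-\Phi(p,y)+\Phi(y,o')-\Phi(y,p)-\Phi(x,o'),\\
h_{s,o'}(y)=\omega_s(y)\,a(x,y,o')\,e^\Psi.
\end{gather*}
In the same region, \eqref{add} gives $\Re\Psi=O(1)$. Moreover, by \eqref{grad} and $[\Phi]_1\lesssim\lambda$,
$$|\nabla_y\Psi|\lesssim\lambda e^{-l/2},\quad |\nabla_{o'}\Psi|\lesssim\lambda e^{-(D-s)/2},\quad |\nabla_y\nabla_{o'}\Psi|\lesssim\lambda e^{-(D-s+l)/2}.$$
Hence
$$\|h_{s,o'}\|_p\lesssim\lambda e^{-s/2},\qquad \|h_{s,o'}-h_{s,o}\|_p\lesssim\lambda^2e^{-D/2}.$$
Now
$$A(x,o')=\sum_s\Big(I_p(h_{s,o'},F)+\int h_{s,o'}(y)w(p,y)\big(F(y,o')-F(y,p)\big)dy\Big),$$
and the last bracket is $O(e^{-\beta l})$. Theorem \ref{poincare} and \eqref{abs} give the continuation and the bound for $|A|$. When $o'$ is replaced by $o$, the changes in $h_{s,o'}$ contribute $O(\lambda^6(1+D)e^{-D/2})$. The change in $F(y,o')$ contributes at most a constant times
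$$\sum_s\lambda e^{-s/2}e^{-\beta(D-s)}\lesssim\lambda e^{-\beta D}.$$
This proves \eqref{claim}.

Split the integrals defining $SF$ and $\cR F$ by means of $\chi(x,y)$ and $1-\chi(x,y)$. The first parts are of the form $c_kA$, with amplitudes
$$a_S=\chi(x,y),\qquad a_{\cR}=\sigma(x,y)-\sigma(x,o)+\big(1-\chi(x,y)\big)\sigma(x,o).$$
Differentiation in $x$ replaces an amplitude $a$ by
$$a'=\nabla_xa+a\,\big(\nabla_x\Phi(x,y)-\nabla_x\Phi(x,o)\big).$$
By \eqref{chain}, a difference $u(x,y)-u(x,o)$ is admissible whenever $\{u\}_0\lesssim1$. It follows that $\lambda^{-1}a_S'$, $\lambda^Na_{\cR}$ and $\lambda^{N-1}a_{\cR}'$ are admissible. The amplitude $a_S$ itself satisfies the same conditions when $d(x,o)$ stays bounded.

The second parts are integrals over $d(x,y)\le2R$. There $e^{\Phi(y,o)-\Phi(x,o)}$ is bounded, and its $o$-derivative is $O(\lambda e^{-d(x,o)/2})$. Its $x$-gradient obeys the same bounds with one more factor $\lambda$. So these parts are estimated directly by Proposition \ref{param} (i) and (iii).

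Altogether, $\nabla SF$, $\lambda^N\cR F$ and $\lambda^N\nabla\cR F$ satisfy \eqref{claim} with $\lambda^{n+7}$ on the right, and $|SF(o,o)|\lesssim\lambda^{n+7}$. By Vitali's theorem, continuity in $(x,o)$ passes from $\Im k>2\eta$ to all of $\Omega$. By analytic continuation, so do $\Gamma$-invariance, the formulas for the gradients, and \eqref{linear}. This proves the estimate for $\cR$.

Finally, apply the interior Schauder estimates to \eqref{linear}, for the function $SF(\cdot,o)-SF(x,o)$ on $B(x,2)$. Their constants are bounded by a fixed power of $\lambda$, as one sees by rescaling balls of radius $1/\lambda$. We obtain the required $C^{1/2}$ bounds for $\nabla SF$ and $\nabla^2SF$. If $d(x,o)>2R+3$, apply them also to the difference of the equations for $o$ and $o'$. Its right-hand side consists of the differences of $F$ and of $\cR F$, and of the term
$$2\big(\nabla\Phi(\cdot,o)-\nabla\Phi(\cdot,o')\big)\cdot\nabla SF(\cdot,o').$$
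All of these carry the factor $e^{-\beta d(x,o)}$. By \eqref{claim}, so does the oscillation of $SF(\cdot,o)-SF(\cdot,o')$ on $B(x,2)$. This gives the remaining part of the norms.
\end{proof}

\section{Consequences for Schr\"odinger operators}\label{conseq}

We fix $N=2C_0+2n+2$. We put $\tau=\lambda^{-2n-2}$ in regime (L) and $\tau=\eps$ in regime (B).

\begin{proposition}\label{exact}
If $\tau$ is small enough, there are a scalar $\mu(k)$ and a function $\varphi_k(x,o)$, holomorphic in $k\in\Omega$, such that, with $z(k)=\rho^2+k^2+\mu(k)$,
\begin{gather*}
(H-z(k))\,e^{\Phi+\varphi}=0\qquad\text{for }d(x,o)>2R,\\
|\mu|+|\varphi(o,o)|+|\nabla\varphi|+|\nabla^2\varphi|\lesssim\tau.
\end{gather*}
In regime {\rm(L)}, $\mu=0$. In regime {\rm(B)}, $\mu(-\bar k)=\overline{\mu(k)}$.
\end{proposition}

\begin{proof}
We look for $\varphi=SF$. By \eqref{linear}, for $d>2R$,
\begin{equation}\label{ricc}
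e^{-\Phi-\varphi}(H^\flat-\rho^2-k^2)e^{\Phi+\varphi}=\sigma+F+\cR F-\nabla\varphi\cdot\nabla\varphi.
\end{equation}

In regime (L) we have $H^\flat=H$, so we must solve
$$F=-\sigma-\cR F+\nabla SF\cdot\nabla SF.$$
Consider a ball in $\cB$ whose radius is a large constant times $\lambda^{-N}$. By Proposition \ref{linprop}, the right-hand side maps this ball into itself, with Lipschitz constant $O(\lambda^{2C_0-N})$.

In regime (B) write $H=H^\flat+P$, where $P=A_2\cdot\nabla^2+A_1\cdot\nabla+V$. The coefficients are real, periodic, and $O(\eps)$ in $C^1$. For $F\in\cB'$ put $W=\Phi+SF$ and
$$\cN(F)=\nabla SF\cdot\nabla SF-A_2\cdot(\nabla^2W+\nabla W\otimes\nabla W)-A_1\cdot\nabla W-V.$$
By \eqref{ricc}, $e^{-W}(H-z)e^W=F-\cN(F)-\mu$ for $d>2R$. We solve
$$F=\cN(F)-\la\cN(F)\ra,\qquad \mu=-\la\cN(F)\ra.$$
By Proposition \ref{linprop}, the map $F\mapsto\cN(F)-\la\cN(F)\ra$ preserves a ball of radius $O(\eps)$ in $\cB'$, with Lipschitz constant $O(\eps)$.

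In both cases the iterates starting from $0$ are holomorphic in $k$ and converge uniformly. In regime (B), replacing $k$ by $-\bar k$ conjugates $G$, $\Phi$ and every iterate.
\end{proof}

\begin{proposition}\label{resolvent}
If $\tau$ is small enough, then for every ball $B$ there is a holomorphic family $\mathbf R(k)$, $k\in\Omega$, of operators on $L^2(B)$ of norm $O(\lambda^n)$, such that
$$\mathbf R(k)=\mathbf 1_B(H-z(k))^{-1}\mathbf 1_B\qquad\text{if }\Im k>3\eta\text{ and }z(k)\notin\mathbb R.$$
\end{proposition}

\begin{proof}
Let $U$ be the operator with kernel
$$U(x,y)=G(x,y)\big(1+\chi(x,y)(e^{\varphi(x,y)}-1)\big).$$
By Proposition \ref{exact}, $(H-z)U=I+K$, where the kernel of $K$ is supported in $\{d\le2R\}$. We have
$$K=\cE+(H-H^\flat-\mu)G+(H-z)(U-G).$$
Consider these operators between $L^2$ spaces of unit balls a bounded distance apart. In regime (L), the first has norm $O(\lambda^{n-N})$ and the second vanishes. In regime (B), the first vanishes and the second has norm $O(\eps)$, since $G$ maps $L^2_{\rm comp}$ to $H^2_{\rm loc}$. In both regimes the third has norm $O(\lambda^{n+2}\tau)$.

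Let $\mathcal D$ be a bounded fundamental domain, and let $Y$ be the space with norm $\sum_\gamma\|f\|_{L^2(\gamma\mathcal D)}$. By the above, $K$ has norm at most $1/2$ on $Y$ when $\tau$ is small. Since $|\varphi|\lesssim\tau(1+d)$, we also have
$$|U(x,y)|\lesssim\lambda^ne^{-(\rho+\Im k-2\eta)d(x,y)},\qquad d\ge2R.$$
Thus $U:Y\to L^2(B)$ is holomorphic in $\Omega$, with norm $O(\lambda^n)$. If $\Im k>3\eta$, then $U$ maps $Y$ into $L^2(X)$ by \eqref{vol}. In that case $v=U(I+K)^{-1}f$ is an $L^2$ solution of $(H-z)v=f$. We set $\mathbf R(k)=\mathbf 1_BU(I+K)^{-1}\mathbf 1_B$.
\end{proof}

We can now prove the result stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\lambda_0\ge1$ so that Proposition \ref{resolvent} holds in regime (L) for all $\lambda\ge\lambda_0$. This choice is uniform in $(g,V)$, so it is not affected if we decrease $\eps$. Put $\Lambda=\lambda_0+3$, and take $\eps$ so small that Proposition \ref{resolvent} also holds in regime (B).

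\emph{The threshold.}
In regime (B), Cauchy's estimates give $z'(k)=2k+O(\eps)$ and $z''(k)=2+O(\eps)$ on a slightly smaller rectangle. By Rouch\'e's theorem $z'$ has exactly one zero $k_*$ there, and $k_*=O(\eps)$. The symmetry of $\mu$ forces $k_*$ to be purely imaginary. Hence
$$E_*=z(k_*)=\rho^2+O(\eps)$$
is real. By Taylor's formula, $z(k)-E_*=(k-k_*)^2(1+O(\eps))$, with a holomorphic last factor. Taking its square root, we get
$$z(k)=E_*+\kappa^2,\qquad \kappa=k+O(\eps).$$
For small $\eps$, the map $k\mapsto\kappa$ has a holomorphic inverse on the rectangle $|\Re\kappa|<\Lambda-1$, $|\Im\kappa|<7\eta/2$.

\emph{Continuation.}
By Proposition \ref{resolvent},
\begin{equation}\label{ident}
\mathbf R(k(\kappa))=\mathbf 1_B(H-E_*-\kappa^2)^{-1}\mathbf 1_B
\end{equation}
near the top of this rectangle, off the imaginary axis. By analyticity, \eqref{ident} holds in both of its upper quadrants. The left-hand side is holomorphic across the imaginary axis, and $B$ is arbitrary. By Stone's formula, $H$ has no spectrum in $(E_*-9\eta^2,E_*)$. On the other hand, comparison of quadratic forms gives $H\ge\rho^2-O(\eps)$. Therefore $\spec H\subset[E_*,\infty)$ for small $\eps$.

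For $\Re\kappa>\lambda_0+1$ we use regime (L), with
$$k=(\kappa^2+E_*-\rho^2)^{1/2}=\kappa+O(\eps).$$
For $\Re\kappa<-\lambda_0-1$ we use complex conjugation, which commutes with $H$. The resulting continuations agree on overlaps, because they all equal the resolvent for $\Im\kappa>0$. This proves (ii) with $E_*$ in place of $E_0$.

\emph{The spectrum.}
Let $f\in L^2$ be nonzero and compactly supported. By (ii), $\la(H-z)^{-1}f,f\ra$ is bounded on bounded subsets of the upper half-plane. So the spectral measure of $f$ is absolutely continuous. Such $f$ are dense, hence $H$ has purely absolutely continuous spectrum.

Again by (ii), the density of this measure is real analytic on $(E_*,\infty)$. Its integral is $\|f\|_{L^2}^2>0$, so its zeros are isolated. Therefore $\spec H=[E_*,\infty)$ and $E_*=E_0$.
\end{proof}

Since the continuation covers all energies, it yields decay for waves without any spectral cutoff.

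\begin{corollary}
Under the assumptions of Theorem \ref{main}, let $f\in C_c^\infty(X)$ and let $u$ solve
$$\partial_t^2u+(H-E_0)u=0,\qquad u(0)=0,\quad \partial_tu(0)=f.$$
Then $\|u(t)\|_{L^2(B)}\le C_{f,B}\,e^{-\eta t/2}$ for every ball $B$ and all $t\ge0$.
\end{corollary}

\begin{proof}
Enlarge $B$ to contain the support of $f$. Put $L=H-E_0$ and $f_j=(L+1)^jf$. For $0<\Im\kappa<\eta$,
$$(L-\kappa^2)^{-1}f=-\sum_{j=0}^{n-1}\frac{f_j}{(1+\kappa^2)^{j+1}}+\frac{(L-\kappa^2)^{-1}f_n}{(1+\kappa^2)^n}.$$
By Theorem \ref{main} (ii), the restriction to $B$ continues to $|\Im\kappa|<\eta$, where it is $O((1+|\kappa|)^{-2})$ in $L^2(B)$. In the formula
$$u(t)=\frac1{2\pi}\int_{\Im\kappa=\eta/2}e^{-it\kappa}(L-\kappa^2)^{-1}f\,d\kappa$$
we restrict to $B$ and move the contour to $\Im\kappa=-\eta/2$.
\end{proof}

We end by comparing Theorem \ref{main} with earlier results. For cocompact negatively curved spaces, \cite{BMP} gives conclusion (i) at the symmetric metrics, whereas we obtain it on an open set of metrics and potentials around each of them. On this set the number of gaps is zero, so the conjecture of \cite{MM} holds there. In contrast with the continuation theorem of Mazzeo and Melrose \cite{MaMe}, the curvature need not converge at infinity.

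Some restriction on $(g,V)$ is necessary in (i), since every noncompact covering of a closed manifold carries periodic metrics with arbitrarily many gaps \cite{ST}. Periodicity is also used in an essential way. Without it, singular continuous spectrum can be embedded even when the curvature tends to $-1$ at infinity \cite{JL}.

\begin{thebibliography}{99}

\bibitem{BMP} W. Ballmann, M. Mukherjee and P. Polymerakis, \emph{On the spectrum of certain Hadamard manifolds}, SIGMA \textbf{19} (2023), 050.

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{BS} J. Br\"uning and T. Sunada, \emph{On the spectrum of periodic elliptic operators}, Nagoya Math. J. \textbf{126} (1992), 159--171.

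\bibitem{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. \textbf{147} (1998), 357--390.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{JL} S. Jitomirskaya and W. Liu, \emph{Noncompact complete Riemannian manifolds with singular continuous spectrum embedded into the essential spectrum of the Laplacian, I. The hyperbolic case}, arXiv:1908.03808.

\bibitem{KP} L. Karp and N. Peyerimhoff, \emph{Spectral gaps of Schr\"odinger operators on hyperbolic space}, Math. Nachr. \textbf{217} (2000), 105--124.

\bibitem{Kl} A. Klein, \emph{Extended states in the Anderson model on the Bethe lattice}, Adv. Math. \textbf{133} (1998), 163--184.

\bibitem{KOS} T. Kobayashi, K. Ono and T. Sunada, \emph{Periodic Schr\"odinger operators on a manifold}, Forum Math. \textbf{1} (1989), 69--79.

\bibitem{Ku} P. Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc. \textbf{53} (2016), 343--414.

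\bibitem{LL} F. Ledrappier and S. Lim, \emph{Local limit theorem in negative curvature}, Duke Math. J. \textbf{170} (2021), 1585--1681.

\bibitem{Li} C. Liverani, \emph{On contact Anosov flows}, Ann. of Math. \textbf{159} (2004), 1275--1312.

\bibitem{MM} M. Marcolli and V. Mathai, \emph{Twisted index theory on good orbifolds, I: noncommutative Bloch theory}, Commun. Contemp. Math. \textbf{1} (1999), 553--587.

\bibitem{MaMe} R. Mazzeo and R. Melrose, \emph{Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature}, J. Funct. Anal. \textbf{75} (1987), 260--310.

\bibitem{MW} R. Miatello and C. Will, \emph{The residues of the resolvent on Damek--Ricci spaces}, Proc. Amer. Math. Soc. \textbf{128} (2000), 1221--1229.

\bibitem{Pa} L. Parnovski, \emph{Bethe--Sommerfeld conjecture}, Ann. Henri Poincar\'e \textbf{9} (2008), 457--508.

\bibitem{ST} R. Schoen and H. Tran, \emph{Complete manifolds with bounded curvature and spectral gaps}, J. Differential Equations \textbf{261} (2016), 2584--2606.

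\bibitem{Su} T. Sunada, \emph{Group $C^*$-algebras and the spectrum of a periodic Schr\"odinger operator on a manifold}, Canad. J. Math. \textbf{44} (1992), 180--193.

\bibitem{Th} L. E. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. \textbf{33} (1973), 335--343.

\bibitem{Xa} F. Xavier, \emph{Convexity and absolute continuity of the Laplace--Beltrami operator}, Math. Ann. \textbf{282} (1988), 579--585.

\end{thebibliography}

\end{document}
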